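\documentclass{amsart}
\usepackage{amssymb,mathtools,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\mydef}[1]{\textbf{#1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Bst}{\mathbf{B}_{\mathrm{st}}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\DT}{\mathbf{D}_{\mathbb{T}}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Br}{\mathbf{Br}}
\newcommand{\Cut}{\mathbf{Cut}}
\newcommand{\CL}{\mathbf{CL}}
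\newcommand{\Disk}{\mathbf{Disk}}
\newcommand{\Disknu}{\mathbf{Disk}^{\mathrm{nu}}}
\newcommand{\Space}{\mathbf{Space}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mk}{\mathrm{mk}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Form}{\mathrm{Form}}
\newcommand{\FormT}{\mathrm{Form}_{\mathbb{T}}}
\newcommand{\CohFT}{\mathrm{CohFT}}
\newcommand{\StFT}{\mathrm{StFT}}
\newcommand{\TFT}{\mathrm{TFT}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\MTSO}{\mathrm{MTSO}(2)}
\newcommand{\gl}{\mathfrak{gl}_1}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Lax}{Lax}
\DeclareMathOperator{\End}{End}
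\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Giv}{Giv}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\title{Graphs, stable curves, and semisimple field theories over ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study algebras over the modular $\infty$-operad of stable curves, that is, homotopy-coherent cohomological field theories.
Using a left Kan extension between two categories of graphs, we show that such an algebra is a field theory on smooth surfaces together with a trivialization of its circle action.
We then prove that these theories split along idempotents, and use this to determine the space of semisimple theories over an arbitrary commutative ring spectrum.
The result is a homotopy-coherent Givental--Teleman classification with no restriction on the coefficients.
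\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many algebraic structures in geometry are organized by graphs with loose ends: an operation sits at each vertex, and the edges say how the operations are combined.
Connected undirected graphs give the modular operads of Getzler and Kapranov \cite{GK}.
The categories of graphs developed in \cite{HRY,Hac} make it possible to speak of modular operads whose axioms hold only up to coherent homotopy, and these have been applied to the moduli of surfaces, for instance in \cite{BR}.

The example for which modular operads were invented is the collection of moduli stacks $\Mbar_{g,n}$ of stable curves.
Algebras over its rational homology are the cohomological field theories of Kontsevich and Manin \cite{KM}.
The main structural result about them is Teleman's theorem \cite{Tel}, which proved a conjecture of Givental \cite{Giv}: the semisimple theories are classified by $\kappa$-classes and by an element of a twisted loop group.
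That theorem concerns cohomology in characteristic zero.
There is now interest both in chain-level theories \cite{DSVV} and in curve counting with other coefficients \cite{AMS}, so it is natural to ask for the algebras over the stacks themselves.
The present paper answers this question in the semisimple case.

Fix a symmetric monoidal $\infty$-category $\cC$.
A \emph{homotopy cohomological field theory} in $\cC$ is an object $V$ with a nondegenerate symmetric form, together with a map of modular $\infty$-operads from stable curves to the endomorphisms of $V$.
We write $\CohFT$ for the space of these, and $\Form$ for the space of objects with a form.
Replacing stable curves by compact oriented surfaces of negative Euler characteristic gives the space $\StFT$ of \emph{stable field theories}.
The underlying object of a stable field theory carries an action of the circle group $\TT$, and we write $\FormT$ for the space of objects with a form and a compatible $\TT$-action.
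Precise definitions are in Section~\ref{sec prelim}.

\begin{maintheorem}[Theorem~\ref{thm kan} and Corollary~\ref{cor pullback}]\label{main 1}
For every symmetric monoidal $\infty$-category $\cC$, there is an equivalence
\[ \CohFT \simeq \StFT \times_{\FormT} \Form. \]
That is, extending a stable field theory to stable curves is the same thing as trivializing its circle action, compatibly with the form.
\end{maintheorem}

This is the modular form of a proposal of Kontsevich (see \cite[\S11]{KS} and \cite{Cos}).
It was proved in genus zero in \cite{DC,KMS}, for operads of curves of arbitrary genus in \cite{OV}, and for properads in \cite{Des}; see also \cite{Tu} for a description of rational chains by sums over graphs.
The modular statement treats all marked points symmetrically, and it includes self-gluings and unpointed curves.
Its proof is short. One computes a left Kan extension and finds the category of Charney and Lee \cite{CL}, whose homotopy type was identified by Ebert and Giansiracusa \cite{EG}.

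Now suppose that $\cC$ is stable and presentably symmetric monoidal.
The main example is the $\infty$-category of modules over a commutative ring spectrum.
The pair of pants makes $\pi_0V=\pi_0\Map(\one,V)$ into a commutative ring, possibly without unit.
Write $\TFT$ for the space of symmetric monoidal functors from the oriented two-dimensional bordism $\infty$-category to $\cC$.
Write $\Cl\subseteq\StFT$ for the space of theories with $V=0$; these only carry information about closed surfaces.

\begin{maintheorem}[Theorem~\ref{thm splitting} and Corollary~\ref{cor unital}]\label{main 2}
The space of stable field theories equipped with an idempotent of $\pi_0V$ is equivalent to $\TFT\times\StFT$.
Consequently, the space of homotopy cohomological field theories whose product has a unit up to homotopy is equivalent to
\[ \bigl(\TFT\times_{\FormT}\Form\bigr)\times\Cl . \]
\end{maintheorem}

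Thus an idempotent in an ordinary ring is enough to split off a summand, with all of its higher coherences.
This summand automatically acquires values on discs and on families of spheres and tori, none of which were part of the original data.
For field theories valued in vector spaces, splitting along idempotents is classical \cite{Saw}.
The coherent statement rests on the contractibility of the Ran space \cite[\S3.4]{BD}, which plays a similar role in Lurie's treatment of quasi-unital algebras \cite[\S5.4]{HA}.

Our main result combines the first two with the theorem of Galatius, Madsen, Tillmann, and Weiss \cite{GMTW}.
Let $E$ be the endomorphism ring spectrum of the unit of $\cC$, let $\gl E$ be its spectrum of units, and let $\MTSO$ be the Madsen--Tillmann spectrum.
A theory is \emph{semisimple of rank $r$} if it is equipped with a basis of $V$ consisting of $r$ orthogonal idempotents.

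\begin{maintheorem}[Theorem~\ref{thm classification} and Proposition~\ref{prop givental}]\label{main 3}
The space of semisimple homotopy cohomological field theories of rank $r$ is equivalent to
\[ \Bigl(\Map\bigl(\tau_{\geq 0}\MTSO,\gl E\bigr)^{r}\times_{\FormT}\Form\Bigr)\times\Cl . \]
Each nonempty fiber of $\Form\to\FormT$ is a torsor under the group
\[ \Giv(V)=\Map_*\bigl(\mathbb{CP}^\infty,\Aut V\bigr)^{hC_2}. \]
\end{maintheorem}

For periodic cohomology in characteristic zero, the mapping space contributes the $\kappa$-classes and $\pi_0\Giv(V)$ is Givental's group, so we find Teleman's list (Example~\ref{ex rational}).
But Theorem~\ref{main 3} applies equally to integral coefficients, to positive characteristic, to $K$-theory, and to the sphere spectrum.
It also describes the whole moduli space of theories, rather than its set of components.
To our knowledge, no classification of this kind was previously available.

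\subsection*{Further directions}
Our theories are coherent by definition, whereas Teleman's theorem is about collections of cohomology classes with no coherence data.
So Theorem~\ref{main 3} does not reprove his result.
We also do not show that the invariants of \cite{AMS} are coherent, and it would be interesting to know whether they are.
Nor do we impose the flat unit axiom, which in a coherent setting is additional structure.

Barkan and Steinebrunner have announced a general comparison between modular $\infty$-operads and symmetric monoidal $\infty$-categories with duals (see the outlook in \cite{BS}).
We do not use it, but it should provide a natural home for the constructions of Section~\ref{sec categories}.

\subsection*{Structure of the paper}
Section~\ref{sec prelim} contains the definitions, and Section~\ref{sec kan} contains the proof of Theorem~\ref{main 1}.
In Section~\ref{sec categories} we construct several auxiliary categories of surfaces, which are used in Section~\ref{sec splitting} to prove Theorem~\ref{main 2}.
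The splitting theorem does not depend on Section~\ref{sec kan}.
Theorem~\ref{main 3} is proved in Section~\ref{sec semisimple}.

\section{Preliminaries}\label{sec prelim}

Throughout, `monoidal' means symmetric monoidal, and $\Fun^\otimes$ denotes the space of monoidal functors.
If $\bN$ is a small monoidal $\infty$-category, then $\Lax(\bN)$ is the $\infty$-category of lax monoidal functors $\bN\to\Space$.
These are the commutative algebras for Day convolution \cite[\S2.2.6]{HA}.
Left Kan extension along a monoidal functor $f$ is monoidal for Day convolution, so the adjunction $f_!\dashv f^*$ lifts to lax monoidal functors.
A monoidal functor $V\colon\bN\to\cC$ determines the object $\End_V=\cC(\one,V(-))$ of $\Lax(\bN)$.

\subsection{Graphs and modular $\infty$-operads}

\begin{definition}
Write $\Br$ for the bordism $\infty$-category of unoriented compact $1$-manifolds.
Let $\bD\subset\Br$ be the wide subcategory of those bordisms in which every component has an incoming endpoint.
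This is an ordinary category.
Its objects are finite sets, and a morphism $J\to I$ is an injection $I\to J$ together with a perfect matching of the complement.
\end{definition}

A morphism $\coprod_{v}J_v\to I$ in $\bD$ is a graph with loose ends, each of whose components contains a vertex.
The vertex $v$ has neighborhood $J_v$, the matched pairs are the internal edges, and the boundary is identified with $I$.
Thus the colored operad $\cG$ underlying $\bD$ is the operad of such graphs under graph substitution.
Its algebras in spaces are the objects of $\Lax(\bD)$.
These are non-connected modular operads, or non-unital circuit algebras; see \cite{Ray} for this point of view.

\begin{definition}
Let $\cG_c\subset\cG$ be the suboperad of connected graphs.
A \mydef{modular $\infty$-operad} is a $\cG_c$-algebra in $\Space$.
\end{definition}

As in \cite{GK}, our modular operads are monochrome and non-unital.
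In the language of \cite{Hac}, a modular $\infty$-operad $P$ gives a Segal presheaf $G\mapsto\prod_{v}P(\operatorname{nb}(v))$ on the category of those graphical maps which send no vertex to an edge.

\begin{example}
Let $\Mbar_I$ be the stack of stable complex curves, possibly disconnected or empty, whose marked points are labelled by $I$.
Gluing and disjoint union make $I\mapsto\Mbar_I$ into a lax monoidal pseudofunctor on $\bD$.
Passing to homotopy types of topological stacks \cite{Noo} gives an object $\Mbar\in\Lax(\bD)$.
The connected curves form a modular $\infty$-operad $\Mbar^c$, with
\[ \Mbar^c(\{1,\dots,n\})=\coprod_{2g-2+n>0}\Mbar_{g,n}. \]
\end{example}

The following lemma lets us work with disconnected curves from now on.

\begin{lemma}\label{lem connected}
For $N\in\Lax(\bD)$, restriction is an equivalence from $\Map_{\Lax(\bD)}(\Mbar,N)$ to the space of maps of modular $\infty$-operads $\Mbar^c\to N$.
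\end{lemma}
\begin{proof}
We show that $\Mbar$ is the free $\cG$-algebra on $\Mbar^c$.
By \cite[\S3.1.3]{HA}, the value of this free algebra at $I$ is the colimit of $\prod_v\Mbar^c(J_v)$ over the category of graphs with boundary $I$ and contractions of connected subgraphs.
The graphs without internal edges form a full subgroupoid.
It is reflective, since we may contract every component, and so it is cofinal.
The colimit over this groupoid is the space of finite disjoint unions of connected stable curves, which is $\Mbar(I)$.
\end{proof}

\subsection{Field theories}

Write $\bB$ for the bordism $\infty$-category of oriented compact surfaces.
Write $\bA$ for the bordism $\infty$-category of compact $1$-manifolds equipped with a circle bundle whose total space is oriented.
This is the tangential structure $\det\colon BO(2)\to BO(1)$.
Taking bases and total spaces gives monoidal functors
\[ \Br \xleftarrow{\ q\ } \bA \longrightarrow \bB . \]
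The second functor is an equivalence on maximal subgroupoids, and it identifies the morphisms without closed components with the disjoint unions of annuli.
Every object of these three categories is dualizable.
We put $\DT=\bD\times_{\Br}\bA$, and write $j\colon\DT\to\bA$ and $q\colon\DT\to\bD$ for the projections.

\begin{definition}
Set $\Form=\Fun^\otimes(\Br,\cC)$ and $\FormT=\Fun^\otimes(\bA,\cC)$.
We call the value of such a functor on a point (respectively, on a circle) its \mydef{state object}.
Restriction along $q$ is a map $\Form\to\FormT$, which gives the state object the trivial $\TT$-action.
\end{definition}

Let $\cC^d$ be the space of dualizable objects of $\cC$, on which $C_2$ acts by duality.
The cobordism hypothesis in dimension one (\cite[Theorem 2.4.18]{Lur}, see also \cite{Har}) gives
\begin{equation}\label{eq cobordism hypothesis}
\Form\simeq(\cC^d)^{hC_2}, \qquad \FormT\simeq\Map(B\TT,\cC^d)^{hC_2},
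\end{equation}
where $C_2$ acts on $B\TT$ by conjugation.
So a point of $\Form$ is an object with a nondegenerate symmetric form.
If $\cC$ is stable, then \eqref{eq cobordism hypothesis} shows that the part of $\Form$ or $\FormT$ with zero state object is contractible.

Call a surface \mydef{stable} if each of its components has negative Euler characteristic.
Since gluing along circles preserves Euler characteristic, the stable surfaces form a lax monoidal subfunctor
\[ \cM\subset\bB(\varnothing,-)\quad\text{in }\Lax(\DT). \]

\begin{definition}\leavevmode
\begin{itemize}
\item A \mydef{homotopy cohomological field theory} is a point $V\in\Form$ together with a map $\Mbar\to\End_V$ in $\Lax(\bD)$.
\item A \mydef{stable field theory} is a point $W\in\FormT$ together with a map $\cM\to\End_W$ in $\Lax(\DT)$.
\item A \mydef{topological field theory} is a monoidal functor $\bB\to\cC$.
\end{itemize}
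We write $\CohFT$, $\StFT$, and $\TFT$ for the spaces of these.
\end{definition}

By Lemma~\ref{lem connected}, the first notion is the one described in the introduction.
In particular, it includes coherently compatible maps $\Mbar_{g,n}\to\cC(\one,V^{\otimes n})$.

\section{Stable curves as a left Kan extension}\label{sec kan}

The goal of this section is the following theorem.

\begin{theorem}\label{thm kan}
There is an equivalence $q_!\cM\simeq\Mbar$ in $\Lax(\bD)$.
\end{theorem}

We first recall the category of Charney and Lee \cite{CL}.

\begin{definition}
The objects of $\CL_I$ are the closed oriented nodal surfaces, with marked points labelled by $I$, such that every component of the complement of the nodes and marked points has negative Euler characteristic.
A morphism $X'\to X$ is an isotopy class of \mydef{collapse maps}.
These are the label-preserving maps which send finitely many disjoint simple closed curves to nodes, and are orientation-preserving homeomorphisms elsewhere.
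Disjoint union and the gluing of marked points make $I\mapsto\CL_I$ into a lax monoidal pseudofunctor on $\bD$.
\end{definition}

\begin{lemma}\label{lem comma}
There is an equivalence $q_!\cM\simeq|\CL_{(-)}|$ in $\Lax(\bD)$.
\end{lemma}
\begin{proof}
Let $\Cut\to\DT$ be the monoidal left fibration classified by $\cM$.
Then $q_!\cM$ is the left Kan extension of the constant functor on a point along $\Cut\to\bD$.
It is therefore the lax monoidal functor $I\mapsto|\Cut\times_{\bD}\bD_{/I}|$.

The objects of $\Cut$ are stable surfaces.
The automorphism group of $\Sigma$ is its group of oriented diffeomorphisms, with no condition on the boundary.
This group has contractible components \cite{EE,ES}, and we write $\Gamma(\Sigma)$ for its group of components.
A morphism out of $\Sigma$ consists of $k$ disjoint pairs of boundary circles, a gluing of each pair, and a diffeomorphism from the glued surface $\Sigma'$ to the target.
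For a fixed choice of pairs, the gluings form a $k$-torus.
The resulting map from this torus to $B\Gamma(\Sigma')$ sends the generators of the fundamental group to the Dehn twists about the $k$ new curves.
Since $\Sigma$ is stable, these curves are essential, non-peripheral, and pairwise non-isotopic, so the twists generate a copy of $\mathbb{Z}^k$.
The homotopy fiber is thus the set $\Gamma(\Sigma')/\mathbb{Z}^k$.
We conclude that $\Cut$ is an ordinary category.
A morphism $\Sigma\to\Sigma'$ is an isotopy class of identifications of $\Sigma$ with the result of cutting $\Sigma'$ along a multicurve.

An object of $\Cut\times_{\bD}\bD_{/I}$ is a stable surface with some of its boundary circles labelled by $I$ and the others matched in pairs.
Collapse each boundary circle to a point and identify the matched points.
This gives an object of $\CL_I$, and every object arises in this way.
By the previous paragraph, this construction is an equivalence of ordinary categories
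\[ \Cut\times_{\bD}\bD_{/I}\simeq\CL_I^{\op}. \]
It commutes with disjoint union and with the gluing of marked points.
The result follows by taking classifying spaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm kan}]
For each $I$, the equivalence $|\CL_I|\simeq\Mbar(I)$ is the theorem of Ebert and Giansiracusa \cite{EG}.
We recall its construction, since we need its compatibility with gluing.

For $X\in\CL_I$, let $D(X)$ be the space of stable curves $C$ equipped with an isotopy class of collapse maps $C\to X$.
This is Bers' deformation space.
It is a contractible manifold, and the map $D(X)\to\Mbar_I$ is \'etale \cite{Bers,HK}.
We may thus regard $D$ as a functor from $\CL_I$ to sheaves of spaces on $\Mbar_I$.
The stalk of its colimit at a curve $C$ is $\colim_X\CL_I(C,X)$, which is contractible.
Equivalences of sheaves on a manifold are detected on stalks, so the colimit is the terminal sheaf.
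Passing to homotopy types, both maps in
\[ \Mbar(I)\longleftarrow\colim_{X\in\CL_I}D(X)\longrightarrow|\CL_I| \]
are equivalences.

Collapse maps can be placed side by side, and can be glued at marked points.
This gives maps $D(X)\times D(X')\to D(X\amalg X')$, and a map $D(X)\to D(d_*X)$ for each morphism $d$ of $\bD$.
These are associative and symmetric, are natural in $X$ and $X'$, and cover the structure maps of the stacks $\Mbar_I$.
Hence the displayed zigzag is a diagram in $\Lax(\bD)$, and Lemma~\ref{lem comma} finishes the proof.
\end{proof}

If $X$ is smooth, then $D(X)$ is Teichm\"uller space.
So the unit $\cM\to q^*\Mbar$ is the expected map, which forgets the boundary parametrizations and includes smooth curves among stable ones.

\begin{corollary}\label{cor pullback}
Restriction along $\cM\to q^*\Mbar$ gives a pullback square
\[ \begin{tikzcd}
\CohFT \rar \dar & \Form \dar \\
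\StFT \rar & \FormT .
\end{tikzcd} \]
\end{corollary}
\begin{proof}
The map between the horizontal fibers at $V\in\Form$ is
\[ \Map_{\Lax(\bD)}(q_!\cM,\End_V)\to\Map_{\Lax(\DT)}(\cM,q^*\End_V), \]
which is the adjunction equivalence.
\end{proof}

\section{Categories of surfaces}\label{sec categories}

In this section we describe stable field theories as monoidal functors, and introduce the categories of marked surfaces which are used to split them.

If $\bN$ is a small monoidal $\infty$-category, we write $\cL\bN=\Fun(\bN^\op,\Sp)$, with the Day convolution.
When $\cC$ is stable and presentably monoidal, colimit-preserving monoidal functors $\cL\bN\to\cC$ are the same as monoidal functors $\bN\to\cC$.
We identify objects of $\bN$ with the corresponding compact generators of $\cL\bN$, so that the mapping spectrum $\hom(S,S')$ is $\Sigma^\infty_+\bN(S,S')$.

The first lemma is a standard application of monadicity; compare \cite[\S5.3]{MNN}.

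\begin{lemma}\label{lem kleisli}
For $N\in\Lax(\bA)$ there is an essentially surjective monoidal functor $\bA\to\bK(N)$, natural in $N$, with the following properties.
\begin{enumerate}
\item There is an equivalence $\bK(N)(\varnothing,-)\simeq N$ in $\Lax(\bA)$.
\item The space of monoidal extensions of $W\colon\bA\to\cC$ to $\bK(N)$ is $\Map_{\Lax(\bA)}(N,\End_W)$.
\item There is an equivalence $\cL\bK(N)\simeq\Mod_{\Sigma^\infty_+N}(\cL\bA)$.
\end{enumerate}
If $\bA\to\bN$ is any essentially surjective monoidal functor, then $\bN\simeq\bK(\bN(\varnothing,-))$.
\end{lemma}
\begin{proof}
Duality is a monoidal equivalence $\bA\simeq\bA^\op$, so we may regard $N$ as a commutative algebra in presheaves of spaces on $\bA$.
Let $\bK(N)$ be the full subcategory of $N$-modules on the objects $N\otimes S$, for $S\in\bA$.
Then $\bK(N)(S,S')\simeq N(S^\vee\amalg S')$, which gives (1).

The functors corepresented by these modules preserve colimits and are jointly conservative.
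Hence the $\infty$-category of $N$-modules is that of presheaves on $\bK(N)$, and stabilizing gives (3).

For (2), we may use the Yoneda embedding to assume that $\cC$ is presentably monoidal.
Then $W$ extends to a monoidal left adjoint on presheaves, whose right adjoint sends $\one$ to $\End_W$.
Extensions of this left adjoint to $N$-modules are commutative algebra maps $W(N)\to\one$ by \cite[Corollary 4.8.5.21]{HA}.
Such a map is the same thing as an algebra map $N\to\End_W$.

Finally, (2) gives a functor $\bK(\bN(\varnothing,-))\to\bN$ which is essentially surjective, and which is an equivalence on mapping spaces out of the unit.
It is fully faithful since all objects are dualizable.
\end{proof}

\begin{lemma}\label{lem j}
For $N\in\Lax(\DT)$ we have
\[ (j_!N)(S)\simeq\coprod_{S=S'\amalg S''}N(S')\times\bA(\varnothing,S''). \]
\end{lemma}
\begin{proof}
The left side is a colimit over $\DT\times_{\bA}\bA_{/S}$.
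Call a morphism of $\bA$ \emph{cap-free} if no component has two incoming ends.
Every morphism factors, in an essentially unique way, as a morphism of $\DT$ followed by a cap-free one.
So the cap-free morphisms with codomain $S$ form a reflective, hence cofinal, subcategory of the indexing category.
This subcategory is the groupoid $\coprod_{S=S'\amalg S''}\bA(\varnothing,S'')$.
\end{proof}

\begin{definition}
Let $\Bst=\bK(j_!\cM)$.
By Lemma~\ref{lem j}, each component of a morphism of $\Bst$ is a stable surface, an annulus, or a circle bundle over a circle.
\end{definition}

There are monoidal functors $\bA\to\Bst\to\bB$, and Lemma~\ref{lem kleisli} gives
\[ \StFT\simeq\Fun^\otimes(\Bst,\cC). \]

\begin{construction}[Labelled surfaces]\label{cns labels}
Let $\bN$ be one of $\bA$, $\Bst$, or $\bB$, and put $N=\bN(\varnothing,-)\in\Lax(\bA)$.
The total space of the left fibration classified by $N$ is a monoidal $\infty$-category of surfaces and gluings.
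Taking components is a monoidal functor from it to finite sets.
A commutative algebra $K$, in spaces or in spectra, thus gives a monoidal functor $\Sigma\mapsto K^{\otimes\pi_0\Sigma}$ on the total space.
Its left Kan extension to $\bA$ is a lax monoidal functor $N\langle K\rangle$, natural in both $N$ and $K$, with
\[ N\langle K\rangle(S)=\colim_{\Sigma\in N(S)}K^{\otimes\pi_0\Sigma}. \]

Let $\{1,e\}$ be the monoid with $e^2=e$, and put $\bN^\mk=\bK(N\langle\{1,e\}\rangle)$.
We call a component \mydef{marked} if it is labelled by $e$.
A component of a composite is marked just when at least one of its pieces is.
There are functors $\bN\to\bN^\mk\to\bN$, which mark nothing and forget the marking, respectively.

The ring spectrum $\sph[\{1,e\}]\simeq\sph\times\sph$ has an automorphism which exchanges the two factors, and so exchanges $e$ and $1-e$.
By Lemma~\ref{lem kleisli}(3), it induces a monoidal automorphism $\sigma$ of $\cL\bN^\mk$ under $\cL\bA$.
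This automorphism is natural in $\bN$.
\end{construction}

We need one more category, in which discs, spheres, and tori are allowed as long as they are marked.

\begin{definition}
Let $X'\subset j^*\bB^\mk(\varnothing,-)$ consist of those marked surfaces whose unmarked components are stable.
This is a lax monoidal subfunctor.
We put $\bX=\bK(j_!X')$.
\end{definition}

By Lemma~\ref{lem j}, separating the marked components from the unmarked ones gives
\begin{equation}\label{eq X}
\bX(\varnothing,S)\simeq\coprod_{S=S_1\amalg S_0}\bB(\varnothing,S_1)\times\Bst(\varnothing,S_0).
\end{equation}
The same lemma shows that $\Bst^\mk(\varnothing,-)\simeq j_!Y'$, where $Y'$ is the subfunctor in which the unmarked components are stable.
The evident map $Y'\to X'$ then supplies the middle arrow in a sequence of monoidal functors
\[ \bA^\mk\longrightarrow\Bst^\mk\longrightarrow\bX\longrightarrow\bB^\mk. \]

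\begin{construction}[Marking everything]\label{cns marking}
Let $\bP\to\bN$ be one of the forgetful functors
\[ \bA^\mk\to\bA,\qquad \Bst^\mk\to\Bst,\qquad \bX\to\bB . \]
In each case, the bordisms all of whose components are marked form a union of components of $\bP(S,S')$, and this union maps by an equivalence to $\bN(S,S')$.

The marked and unmarked cylinders form a submonoid $\TT\times\{1,e\}$ of the endomorphisms of the circle $V\in\bP$.
Thus the marked cylinder $\epsilon$ is a coherent idempotent.
Let $V_1$ be its image in the idempotent completion $\bP^\natural$.
The space of maps between two tensor powers of $V_1$ consists of those bordisms in which every component with nonempty boundary is marked.
Requiring that the closed components be marked as well defines a monoidal subcategory of $\bP^\natural$.
The forgetful functor restricts to an equivalence from this subcategory to $\bN$.
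Its inverse gives a monoidal functor
\[ m\colon\bN\longrightarrow\bP^\natural\longrightarrow\cL\bP , \]
which sends the circle to $V_1$ and marks every component of a bordism.
The three functors $m$ are compatible with $\bA\to\Bst\to\bB$.
\end{construction}

\section{Splitting along idempotents}\label{sec splitting}

From now on, $\cC$ is stable and presentably monoidal.
Our aim in this section is to prove Theorem~\ref{main 2}.
We first show that $\bX$ is obtained from $\Bst$ by freely adjoining an idempotent.
We then show that $\bX$ decomposes as a product after linearization.

\subsection{Adjoining an idempotent}

Let $\Disk$ be the monoidal $\infty$-category of finite disjoint unions of oriented $2$-discs and embeddings.
It is a subcategory of $\bB$, where a disc corresponds to its boundary circle and an embedding corresponds to its complement.
Let $\Disknu\subset\Disk$ consist of the embeddings which are surjective on components.
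The complement of such an embedding is a union of stable surfaces and annuli, so the inclusion $\Disknu\to\bB$ lifts to $\Bst$.

A \mydef{disc algebra} is a monoidal functor out of $\Disknu$, that is, a non-unital framed $\mathbb{E}_2$-algebra.
The state object of a stable field theory is thus a disc algebra.
So is the sphere spectrum $\sph$.

\begin{lemma}\label{lem idempotents}
If $T$ is a disc algebra in spectra, then the space of disc algebra maps $\sph\to T$ is equivalent to the set of idempotents of $\pi_0T$.
\end{lemma}
\begin{proof}
Non-unital $\mathbb{E}_2$-algebras are equivalent to augmented ones by adjoining a unit \cite[\S5.4.4]{HA}, and this construction takes $\sph$ to $\sph\times\sph$.
This ring spectrum is \'etale over $\sph$.
By \cite[Corollary 7.5.4.6]{HA}, the space of $\mathbb{E}_2$-maps from it to any $\mathbb{E}_2$-ring is the set of ring homomorphisms on $\pi_0$.
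Hence the space of non-unital $\mathbb{E}_2$-maps $\sph\to T$ is the set of idempotents.
The space of disc algebra maps is obtained from this one by taking homotopy fixed points for $\TT$.
This changes nothing, since $\TT$ is connected and the space is discrete.
\end{proof}

\begin{lemma}\label{lem Lambda}
Let $\cY$ be stable and presentably monoidal, and let $V$ be a disc algebra in $\cY$ whose underlying object is dualizable.
The functor $T\mapsto\hom(\one,V\otimes T)$, from commutative algebras in $\cY$ to disc algebras in spectra, has a left adjoint $\Lambda$.
The natural map
\[ \int^{U\in\Disknu}B(U)\otimes V(U)^\vee\longrightarrow\Lambda(B) \]
is an equivalence in $\cY$.
\end{lemma}
\begin{proof}
The functor is accessible, and it preserves limits because $V$ is dualizable, so $\Lambda$ exists.
The unit of the adjunction gives a natural transformation $B(U)\otimes\one\to V(U)\otimes\Lambda(B)$, and hence the displayed map.
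Both sides preserve sifted colimits in $B$.
It is therefore enough to treat the free disc algebra $B$ on a spectrum $W$ with $\TT$-action.

In this case $\Lambda(B)\simeq\Sym((W\otimes V^\vee)_{h\TT})$ by the universal property.
On the other hand, $B$ is the left Kan extension of $U\mapsto W^{\otimes U}$ from the maximal subgroupoid of $\Disknu$.
The coend is thus the colimit of $W^{\otimes U}\otimes(V^\vee)^{\otimes U}$ over this groupoid.
This is the same symmetric algebra, and the displayed map is the identification between the two.
\end{proof}

Let $F$ be a connected compact oriented surface.
Write $\mathcal{D}_F$ for the $\infty$-category of nonempty objects $U\in\Disknu$ equipped with an embedding into the interior of $F$.
If $F$ is a sphere, let $\mathcal{D}'_F\subset\mathcal{D}_F$ be the full subcategory where $U$ has at least two components.
Otherwise, put $\mathcal{D}'_F=\mathcal{D}_F$.
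The next lemma is a form of the contractibility of the Ran space.

\begin{lemma}\label{lem ran}
The classifying space of $\mathcal{D}'_F$ is acyclic.
\end{lemma}
\begin{proof}
We begin with $\mathcal{D}_F$.
Let $K=\sph\times\sph$, regarded as the result of adjoining a unit to $\sph$.
Then
\[ K^{\otimes U}\simeq\bigoplus_{U'\subseteq\pi_0U}\sph \]
is the left Kan extension of the constant functor $\sph$ along $\Disknu\to\Disk$.
So the factorization homology of $K$ over the interior of $F$ is $\sph\oplus\Sigma^\infty_+|\mathcal{D}_F|$, where the first summand comes from the empty set of discs.

Since $K$ is commutative, this factorization homology is also the tensor $F\otimes K$ in commutative ring spectra \cite[Proposition 5.1]{AF}.
All spaces of maps out of $K$ are discrete and $F$ is connected, so $F\otimes K\simeq K$.
Comparing homology groups shows that $|\mathcal{D}_F|$ is acyclic.

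Now suppose that $F$ is a sphere.
The cofiber of $\Sigma^\infty_+|\mathcal{D}'_F|\to\Sigma^\infty_+|\mathcal{D}_F|$ is the colimit over $(\Disknu)^\op$ of a functor which vanishes unless $U$ is a single disc.
Write $H$ for the value of this functor on the disc.
The coend of such a functor with a disc algebra $B$ is $(H\otimes QB)_{h\TT}$.
Here $Q$ is the functor of derived indecomposables, which is given by the relative composition product with the operations of arity one.
It is left adjoint to the functor which equips a spectrum with $\TT$-action with the zero product.
A ring with zero product has exactly one idempotent, so $Q\sph=0$ by Lemma~\ref{lem idempotents}.
Taking $B=\sph$, we see that the cofiber vanishes.
\end{proof}

\begin{proposition}\label{prop X universal}
The space $\Fun^\otimes(\bX,\cC)$ is equivalent to the space of pairs $(Z,e)$, where $Z$ is a stable field theory with state object $V$ and $e\in\pi_0V$ is an idempotent.
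The equivalence restricts a functor to $\Bst$ and evaluates it on the marked disc.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem Lambda} to the circle in $\cY=\cL\Bst$, and put $\Lambda=\Lambda(\sph)$.
Let $Z\colon\cY\to\cC$ be a monoidal left adjoint, with right adjoint $Z^R$.
Extensions of $Z$ to $\Mod_\Lambda(\cY)$ are algebra maps $\Lambda\to Z^R\one$.
These correspond to disc algebra maps
\[ \sph\longrightarrow\hom(\one,S^1\otimes Z^R\one)\simeq\hom_{\cC}(\one,V), \]
where we have used that the circle is dualizable.
By Lemma~\ref{lem idempotents}, these are the idempotents of $\pi_0V$.

By Lemma~\ref{lem kleisli}(3), $\cL\bX$ is the $\infty$-category of modules over the commutative algebra $\Sigma^\infty_+\bX(\varnothing,-)$ in $\cY$.
The marked disc is a contractible subalgebra of the disc algebra $\bX(\varnothing,S^1)$.
It therefore determines an algebra map $\Lambda\to\Sigma^\infty_+\bX(\varnothing,-)$, and it remains to show that this map is an equivalence.
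By Lemma~\ref{lem Lambda}, its value at $S$ is obtained by applying $\Sigma^\infty_+$ to the map
\begin{equation}\label{eq capping}
\colim_{U\in(\Disknu)^\op}\Bst(U,S)\longrightarrow\bX(\varnothing,S)
\end{equation}
which fills in the incoming circles with marked discs.

Fix a point $\Sigma\in\bX(\varnothing,S)$.
Colimits of spaces are universal, so the homotopy fiber of \eqref{eq capping} over $\Sigma$ is the colimit of the homotopy fibers of the maps $\Bst(U,S)\to\bX(\varnothing,S)$.
By isotopy extension, such a fiber is the space of embeddings of $U$ into the interior of $\Sigma$ which meet exactly the marked components, and whose complement is a morphism of $\Bst$.
Removing at least one disc from a connected surface leaves a stable surface or an annulus, unless we remove exactly one disc from a sphere.
So the homotopy fiber of \eqref{eq capping} is $\prod_F|\mathcal{D}'_F|$, where $F$ ranges over the marked components of $\Sigma$.
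This is acyclic by Lemma~\ref{lem ran}.
Hence \eqref{eq capping} is a homology equivalence, and it becomes an equivalence after applying $\Sigma^\infty_+$.
\end{proof}

\subsection{The splitting theorem}

In $\cL\bX$ the circle decomposes as $V_1\oplus V_0$, where $V_1$ is the image of $\epsilon$ and $V_0$ is the image of $1-\epsilon$.
Constructions~\ref{cns labels} and~\ref{cns marking} give two monoidal functors
\[ \bB\xrightarrow{\ m\ }\cL\bX, \qquad \Bst\xrightarrow{\ m\ }\cL\Bst^\mk\xrightarrow{\ \sigma\ }\cL\Bst^\mk\longrightarrow\cL\bX . \]
The first sends the circle to $V_1$ and labels every component by $e$.
The second sends the circle to $V_0$ and labels every component by $1-e$.
Finite products of monoidal $\infty$-categories are also coproducts, so these combine into a monoidal left adjoint
\[ \Phi\colon\cL(\bB\times\Bst)\longrightarrow\cL\bX . \]
The same construction gives $\Phi_\bA\colon\cL(\bA\times\bA)\to\cL\bA^\mk$.
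By the naturality of $m$ and $\sigma$, the following square commutes.
\begin{equation}\label{eq Phi square}
\begin{tikzcd}
\cL(\bA\times\bA) \rar{\Phi_\bA} \dar & \cL\bA^\mk \dar \\
\cL(\bB\times\Bst) \rar{\Phi} & \cL\bX
\end{tikzcd}
\end{equation}

\begin{proposition}\label{prop Phi}
The functors $\Phi$ and $\Phi_\bA$ are equivalences.
\end{proposition}
\begin{proof}
The functor $\Phi$ sends the compact generators $(S_1,S_0)$ to the compact objects $V_1^{\otimes S_1}\otimes V_0^{\otimes S_0}$, and these generate $\cL\bX$.
All of these objects are dualizable, so it is enough to show that $\Phi$ is an equivalence on mapping spectra from the unit to $(S_1,S_0)$.
Fix $S$ and take the sum over all decompositions $S=S_1\amalg S_0$.
We must show that
\[ \bigoplus_{S=S_1\amalg S_0}\Sigma^\infty_+\bigl(\bB(\varnothing,S_1)\times\Bst(\varnothing,S_0)\bigr)\longrightarrow\Sigma^\infty_+\bX(\varnothing,S) \]
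is an equivalence.

Use \eqref{eq X} to regard this as an endomorphism of $\Sigma^\infty_+\bX(\varnothing,S)$.
This spectrum is a sum $\bigoplus_{k\geq0}M_k$, where $M_k$ comes from the surfaces with exactly $k$ unmarked components.
The endomorphism keeps the marked components as they are, and labels each unmarked component by $1-e$.
It therefore takes $M_k$ into $\bigoplus_{l\leq k}M_l$.
Its component $M_k\to M_k$ is obtained by applying, on each of these $k$ components, the ring map $\sph[\{1,e\}]\to\sph$ which sends $e$ to $0$.
Since this sends $1-e$ to $1$, that component is the identity.
The endomorphism is thus an equivalence on each finite sum $\bigoplus_{l\leq k}M_l$, and hence on their colimit.

The argument for $\Phi_\bA$ is identical, with $\bA$ in place of both $\bB$ and $\Bst$.
\end{proof}

Restriction along $\bA\to\bA^\mk$ now defines the \mydef{orthogonal sum}
\[ \oplus\colon\FormT\times\FormT\simeq\Fun^\otimes(\bA^\mk,\cC)\longrightarrow\FormT . \]
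There is a natural equivalence $W\oplus0\simeq W$.
Indeed, the composite $\bA^\mk\to\bA\xrightarrow{W}\cC$ corresponds under $\Phi_\bA$ to the pair $(W,0)$, and its restriction to $\bA$ is $W$.

\begin{theorem}\label{thm splitting}
There is an equivalence $(Z,e)\mapsto(Z_1,Z_0)$ from the space of stable field theories with an idempotent to $\TFT\times\StFT$.
It has the following properties.
\begin{enumerate}
\item The restriction of $Z$ to $\bA$ is naturally the orthogonal sum of the restrictions of $Z_1$ and $Z_0$.
\item The state object of $Z$ is $V_1\oplus V_0$, where $V_i$ is the state object of $Z_i$. Up to homotopy, its product is the componentwise one, and $e$ is the unit of $V_1$.
\end{enumerate}
\end{theorem}
\begin{proof}
The equivalence is given by Propositions~\ref{prop X universal} and~\ref{prop Phi}, and (1) follows from the square \eqref{eq Phi square}.
For (2), the unmarked pair of pants is the sum of the pair of pants labelled by $e$ and the one labelled by $1-e$.
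These are sent to the products of $Z_1$ and $Z_0$, respectively.
The marked disc is sent both to $e$ and to the unit of $Z_1$.
\end{proof}

\begin{corollary}\label{cor unital}
The space of homotopy cohomological field theories whose product has a unit up to homotopy is equivalent to $(\TFT\times_{\FormT}\Form)\times\Cl$.
\end{corollary}
\begin{proof}
A homotopy unit is an idempotent of $\pi_0V$, and it is unique if it exists.
By Theorem~\ref{thm splitting}(2), an idempotent $e$ is a homotopy unit if and only if $V_0=0$.
So the stable field theories with a homotopy unit form a space equivalent to $\TFT\times\Cl$.
The part of $\FormT$ with zero state object is contractible.
By Theorem~\ref{thm splitting}(1), the map $\TFT\times\Cl\to\FormT$ is therefore the projection to $\TFT$ followed by restriction to $\bA$.
Now apply Corollary~\ref{cor pullback}.
\end{proof}

\begin{remark}
By Corollary~\ref{cor pullback}, $\Cl$ is also the space of homotopy cohomological field theories with zero state object.
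Such a theory assigns nothing to a connected curve with a marked point.
It consists of $E$-cohomology cocycles on the stacks $\Mbar_{g,0}$, together with coherent null-homotopies of their restrictions along the gluing maps.
Since the axioms impose no further condition on these cocycles, the factor $\Cl$ cannot be avoided when unpointed curves are included.
\end{remark}

\section{Semisimple theories}\label{sec semisimple}

We now assemble the classification.
Recall that $E=\hom(\one,\one)$.

\begin{definition}
An \mydef{idempotent basis} for a theory with state object $V$ is a list of pairwise orthogonal idempotents $e_1,\dots,e_r\in\pi_0V$ such that the induced map $\one^{\oplus r}\to V$ is an equivalence.
We write $\CohFT^{\mathrm{ss}}_r$ and $\StFT^{\mathrm{ss}}_r$ for the spaces of theories equipped with an idempotent basis of length $r$.
\end{definition}

If $\pi_0E$ is nonzero and has no nontrivial idempotents, then an idempotent basis is unique up to order.
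In that case, forgetting the basis amounts to taking homotopy orbits for the symmetric group.

Call a topological field theory \mydef{invertible} if it factors through the Picard space of $\cC$, and write $\mathrm{Inv}\subseteq\TFT$ for the space of these.
The following description is well known.

\begin{lemma}\label{lem invertible}
A topological field theory is invertible if and only if its unit $\one\to V$ is an equivalence.
Moreover,
\[ \mathrm{Inv}\simeq\Map\bigl(\tau_{\geq0}\MTSO,\gl E\bigr). \]
\end{lemma}
\begin{proof}
The condition is clearly necessary.
If the unit is an equivalence, then so is the product, by the unit law.
The counit and the coproduct are dual to these, so they are equivalences as well.
Every bordism is obtained from these four by composition, disjoint union, and symmetries, so the theory is invertible.

An invertible theory is thus a map of infinite loop spaces from $|\bB|$ to the Picard space.
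By \cite{GMTW}, with the infinite loop structure identified in \cite{Ngu}, we have $|\bB|\simeq\Omega^{\infty}\Sigma\,\MTSO$.
This space is connected, since every closed oriented $1$-manifold bounds.
The component of the unit in the Picard space is $\Omega^\infty\Sigma\,\gl E$, and the formula follows.
\end{proof}

Restricting to $\bA$ and taking orthogonal sums gives a map $\mathrm{Inv}^r\to\FormT$.

\begin{theorem}\label{thm classification}
There are equivalences
\begin{align*}
\StFT^{\mathrm{ss}}_r &\simeq \Map\bigl(\tau_{\geq0}\MTSO,\gl E\bigr)^r\times\Cl,\\
\CohFT^{\mathrm{ss}}_r &\simeq \Bigl(\Map\bigl(\tau_{\geq0}\MTSO,\gl E\bigr)^r\times_{\FormT}\Form\Bigr)\times\Cl .
\end{align*}
\end{theorem}
\begin{proof}
Suppose that we split a stable field theory along an idempotent $e_1$.
By Theorem~\ref{thm splitting}(2), the idempotents orthogonal to $e_1$ are precisely the idempotents of the second summand.
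By induction, the space of stable field theories with $r$ pairwise orthogonal idempotents is equivalent to $\TFT^r\times\StFT$.

Under this equivalence the state object is $V_1\oplus\dots\oplus V_r\oplus V_0$, and $e_i$ is the unit of $V_i$.
So the $e_i$ form a basis if and only if each unit $\one\to V_i$ is an equivalence and $V_0=0$.
By Lemma~\ref{lem invertible}, this gives $\StFT^{\mathrm{ss}}_r\simeq\mathrm{Inv}^r\times\Cl$, and hence the first equivalence.

By Theorem~\ref{thm splitting}(1), and the contractibility of the part of $\FormT$ with zero state object, the map $\mathrm{Inv}^r\times\Cl\to\FormT$ is the projection to $\mathrm{Inv}^r$ followed by the orthogonal sum.
The second equivalence now follows from Corollary~\ref{cor pullback}.
\end{proof}

It remains to describe the space of trivializations of the circle action.
If $V\in\Form$, then $C_2$ acts on $\Aut V$ by taking the inverse of the adjoint, and on $\mathbb{CP}^\infty=B\TT$ by conjugation.
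We define the \mydef{Givental group} to be
\[ \Giv(V)=\Map_*(\mathbb{CP}^\infty,\Aut V)^{hC_2}. \]

\begin{proposition}\label{prop givental}
Let $W\in\FormT$, and let $V\in\Form$ be obtained from $W$ by forgetting the circle action.
The fiber of $\Form\to\FormT$ over $W$ is either empty or a torsor under $\Giv(V)$.
\end{proposition}
\begin{proof}
Under \eqref{eq cobordism hypothesis}, the map $s\colon\Form\to\FormT$ is induced by $B\TT\to\ast$.
The base point of $B\TT$ is fixed by $C_2$, so evaluation there gives a retraction $\rho$ of $s$, with $\rho(W)=V$.
Regard $s$ as a map of spaces over $\Form$.
Its fiber over $W$ is then the space of paths from $s(V)$ to $W$ inside the fiber of $\rho$ over $V$.
This latter fiber is $\Map_*(B\TT,\cC^d)^{hC_2}$, and its loop space at $s(V)$ is $\Giv(V)$.
\end{proof}

This completes the proof of Theorem~\ref{main 3}.
In rank one, the answer can be expressed by a single spectrum.
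Write $\mathfrak{pic}\,\cC$ for the Picard spectrum of $\cC$.

\begin{corollary}
There is an equivalence $\CohFT^{\mathrm{ss}}_1\simeq\Map(\mathbb{M},\mathfrak{pic}\,\cC)\times\Cl$, where $\mathbb{M}$ is the pushout of the diagram of spectra
\[ \Sigma\,\tau_{\geq0}\MTSO\longleftarrow BO(2)^{1-\det}\longrightarrow BO(1)^{1-\det}. \]
\end{corollary}
\begin{proof}
By \cite{GMTW,Ngu}, these three connective spectra correspond to $|\bB|$, $|\bA|$, and $|\Br|$.
A monoidal functor out of $\bA$ or $\Br$ with invertible state object factors through the Picard space, since its evaluation and coevaluation maps are equivalences.
So $\mathrm{Inv}\times_{\FormT}\Form\simeq\Map(\mathbb{M},\mathfrak{pic}\,\cC)$, and Theorem~\ref{thm classification} applies.
\end{proof}

\begin{example}[Characteristic zero]\label{ex rational}
Let $k$ be a field of characteristic zero, and let $\cC$ be the $\infty$-category of modules over the commutative differential graded algebra $E=k[\beta^{\pm1}]$, where $\beta$ has degree two.
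The logarithm gives $\gl E\simeq k^\times\times\tau_{\geq1}E$.
We have $\pi_0\MTSO=\mathbb{Z}$, detected by half of the Euler characteristic $\chi$.
In positive degrees, the rational cohomology of $\MTSO$ has a basis given by the classes $\kappa_i$.
Hence the components of $\mathrm{Inv}$ correspond to the multiplicative characteristic classes
\[ \theta^{\chi/2}\exp\Bigl(\sum_{i\geq1}a_i\kappa_i\Bigr),\qquad \theta\in k^\times,\quad a_i\in k. \]
For $V=E^{\oplus r}$, the group $\pi_0\Giv(V)$ consists of those matrix-valued power series $R(z)=1+R_1z+\cdots$ with
\[ R(z)R(-z)^*=1 . \]
These are the two kinds of parameters in the classification of Givental and Teleman \cite{Giv,Tel}.
For a general ring spectrum neither the logarithm nor this description of the cohomology is available, and Theorem~\ref{thm classification} says what takes their place.
\end{example}

\end{document}
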